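\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf{d}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{problem}{Problem}

\begin{document}
\title{The asymptotic number of Birch partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed $d$, any $k(d+1)$ points in $\R^d$ have at least $(k!)^de^{-o(k)}$ Birch partitions for one and the same point. This is sharp up to the subexponential factor. It follows that Sierksma's conjectured bound for the number of Tverberg partitions into $q$ blocks holds up to a factor $e^{o(q)}$, in every dimension and for arbitrary $q$, as soon as $d$ spare points are allowed. The proof combines a min-max argument with a fixed point argument, and uses no group action.
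\end{abstract}

\section{Introduction}

Birch~\cite{birch} proved the following statement for $d=2$ in 1959. For general $d$ it is a consequence of Tverberg's theorem.

\begin{theorem}
Any $k(d+1)$ points in $\R^d$ can be split into $k$ sets of $d+1$ points whose convex hulls have a common point.
\end{theorem}

Hell~\cite{hell-birch} began to count these partitions.

\begin{definition*}
Let $X\subset\R^d$ have $k(d+1)$ points. A \emph{Birch partition for $p\in\R^d$} splits $X$ into $k$ blocks of size $d+1$, all of whose convex hulls contain $p$. We write $B_p(X)$ for the number of unordered Birch partitions for $p$, and put $B(X)=\max_pB_p(X)$.
\end{definition*}

Hell showed that, in general position, $B_p(X)$ is either zero or at least $k!$. If $X$ has $k$ points close to each vertex of a simplex, then the center of the simplex has $(k!)^d$ Birch partitions. Our first theorem says that every set does almost as well at a suitable point.

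\begin{theorem}\label{thm-birch}
Fix $d\geq1$.
\begin{enumerate}[\rm i)]
\item For every $\alpha>0$ and all $k\geq k_0(d,\alpha)$, every set $X$ of $k(d+1)$ points in $\R^d$ satisfies
\[B(X)\geq e^{-\alpha k}\,(k!)^d.\]
\item For every $k$ there is such a set with $B(X)\leq k^{O(1)}(k!)^d$.
\end{enumerate}
\end{theorem}

The main reason for counting Birch partitions is their relation to the next theorem~\cite{tverberg}.

\begin{theorem}[Tverberg]
Every set $Y$ of $(q-1)(d+1)+1$ points in $\R^d$ has a partition into $q$ blocks whose convex hulls intersect.
\end{theorem}

Let $T(Y)$ be the number of these \emph{Tverberg partitions}. Sierksma conjectured in 1979 that $T(Y)\geq((q-1)!)^d$; see the survey~\cite{survey}. This was confirmed for $d=2$, $q=3$ by Hell~\cite{hell-constraints}, and recently again by Sober\'on~\cite{soberon}. Equivariant topology gave lower bounds for primes $q$ (Vu\v{c}i\'c and \v{Z}ivaljevi\'c~\cite{vz}), for prime powers (Hell~\cite{hell-number}), and lately for all $q$ (M.~Blagojevi\'c and P.~Blagojevi\'c~\cite{bb}). For fixed $d$, these bounds have order at most $(q!)^{(d-1)/2+o(1)}$. Hell's bound for Birch partitions gives $T(Y)\geq(q-d)!$.

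Our second theorem reaches Sierksma's number up to a subexponential factor.

\begin{theorem}\label{thm-tverberg}
Fix $d\geq1$ and $\alpha>0$, and let $q$ be sufficiently large. If $X\subset\R^d$ has at least $q(d+1)$ points, then the mean of $T(Y)$ over all subsets $Y\subset X$ of size $(q-1)(d+1)+1$ is at least
\[e^{-\alpha q}\,((q-1)!)^d.\]
\end{theorem}

Note that $q(d+1)$ exceeds Tverberg's number by $d$. We have not been able to remove these $d$ spare points or the factor $e^{-\alpha q}$, so we do not prove Sierksma's conjecture itself. The proof gives no explicit value for $k_0$.

In Section~\ref{sec-selection}, we find a point $p$ and a \emph{fractional} Birch partition for $p$ of large entropy. The tool is a weighted form of the first selection lemma of Boros and F\"uredi~\cite{bf} and B\'ar\'any~\cite{barany}, with the constant conjectured by Bukh, Matou\v{s}ek and Nivasch~\cite{bmn}. We prove it in full. The min-max view of selection lemmas is due to Gromov~\cite{gromov}; see also Karasev~\cite{karasev}. Identifying the critical points of low index follows the pattern of Marques and Neves~\cite{mn}.

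In Section~\ref{sec-birch}, we pass from fractional partitions to true ones and prove Theorem~\ref{thm-birch}. Counting matchings by the entropy of a fractional matching goes back to Cuckler and Kahn~\cite{ck}. The difficulty is that $p$ may have no Birch partition at all, because of divisibility obstacles of the kind studied by Keevash and Mycroft~\cite{km}. We remove them by moving $p$, and show that this changes almost none of the simplices around it. Theorem~\ref{thm-tverberg} is deduced in Section~\ref{sec-tverberg}.

\section{On the number of simplices around a point}\label{sec-selection}

Throughout, we put
\[D=d+1,\qquad\gamma=\frac{D!}{D^D}.\]
For a finite set $Y\subset\R^d$, let $H_p(Y)$ be the family of $D$-subsets of $Y$ whose convex hull contains $p$. Its members are called \emph{edges}. We call $p$ \emph{generic for $Y$} if it is not in the convex hull of $d$ or fewer points of $Y$. We write $\sigma-y+x$ for $(\sigma\setminus\{y\})\cup\{x\}$.

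The first lemma is standard. Part i) also underlies the evenness theorem of~\cite{hell-birch}.

\begin{lemma}\label{lem-exchange}
\begin{enumerate}[\rm i)]
\item If $p\in\conv\{y_0,\dots,y_d\}$ and $x\in\R^d$, then $p$ stays in the convex hull when a suitable $y_i$ is replaced by $x$.
\item Let $p$ be generic for $Y$. Then every subset of $Y$ with $p$ in its convex hull contains an edge. Any two edges are joined by a sequence of edges in which consecutive ones differ in one point.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), assume $x\neq p$. The last point of the hull on the ray from $x$ through $p$ lies in the hull of $d$ of the $y_i$. The first part of ii) is Carath\'eodory's theorem. For the second, the ways of writing $p$ as a convex combination of $Y$ form a simple polytope. Its vertices correspond to the members of $H_p(Y)$, and its graph is connected.
\end{proof}

Let the origin be generic for $Y$, and let $\Delta_Y$ be the simplex of probability measures on $Y$. For $\mu\in\Delta_Y$ put
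\[P(\mu)=D!\sum_{\sigma\in H_0(Y)}\ \prod_{x\in\sigma}\mu_x.\]
This is the probability that $D$ independent points with law $\mu$ have the origin in their convex hull.

\begin{lemma}\label{lem-index}
Let $\mu$ be a critical point of the restriction of $P$ to an open face of $\Delta_Y$, with $P(\mu)>0$. If the Hessian of this restriction has at most $d$ negative eigenvalues, then $P(\mu)=\gamma$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ has full support. Let $\sigma$ be a random edge, chosen with probability proportional to $\prod_{x\in\sigma}\mu_x$. By Euler's identity, criticality means that $\Pr[x\in\sigma]=D\mu_x$ for all $x$.

Give $\R^Y$ the inner product $\langle g,h\rangle=\sum_xD\mu_xg_xh_x$, and write $g(\sigma)=\sum_{x\in\sigma}g_x$. Define an operator $\Gamma$ by $(\Gamma g)_x=\mathbb E[g(\sigma)\mid x\in\sigma]$. Since $\langle g,\Gamma h\rangle=\mathbb E[g(\sigma)h(\sigma)]$, it is self-adjoint and positive semidefinite. Its diagonal entries are $1$, and $\Gamma\mathbf1=D\mathbf1$. For $g\perp\mathbf1$ we have
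\[\frac{P(\mu+t\mu g)}{P(\mu)}=\mathbb E\prod_{x\in\sigma}(1+tg_x)=1+\frac{t^2}2\langle g,\Gamma g-g\rangle+O(t^3).\]
So the negative eigenvalues of the Hessian correspond to the eigenvalues $\theta<1$ of $\Gamma$ on $\mathbf1^\perp$. On this space, of dimension $|Y|-1$, the trace of $\Gamma$ is $|Y|-D$. Hence $\sum_\theta(1-\theta)=d$, the sum being over all its eigenvalues. Every term is at most $1$, and by assumption at most $d$ terms are positive. Thus $d$ eigenvalues vanish.

It follows that the space $G$ of all $g$ for which $g(\sigma)$ is the same on all edges has dimension at least $D$. Fix an edge $\sigma_0$. For $x\notin\sigma_0$ choose $y(x)\in\sigma_0$ such that $\sigma_0-y(x)+x$ is an edge, and put $y(x)=x$ on $\sigma_0$. Every $g\in G$ satisfies $g_x=g_{y(x)}$. By dimension, $G$ is spanned by the indicator functions of the $D$ fibers of $y$.

So every edge is a transversal of these fibers. By Lemma~\ref{lem-exchange}~i), every transversal is then an edge. Summing $\Pr[x\in\sigma]=D\mu_x$ over a fiber shows that the fiber has measure $1/D$. Therefore $P(\mu)=D!/D^D$.
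\end{proof}

\begin{proposition}\label{prop-selection}
Let $X\subset\R^d$ be finite, and let $p\mapsto\mu_p$ be a continuous map from $\R^d$ to $\Delta_X$. Then there is a point $p$ that lies in the convex hull of $D$ independent points of law $\mu_p$ with probability at least $\gamma$.
\end{proposition}

\begin{proof}
Take a cube $Q$ containing the $1$-neighborhood of $\conv X$. Let $0<\eta<1/4$, and triangulate $Q$ with simplices of diameter less than $\eta$. Denote the barycentric coordinates of $p\in Q$ by $\beta_v(p)$. For every $x\in X$ and every vertex $v$, choose a point $y_{x,v}$ within $\eta$ of $x-v$. We take these points distinct, and such that the origin is generic for the set $Y$ they form. Define
\[\phi:Q\to\Delta_Y,\quad\phi(p)_{y_{x,v}}=\mu_p(x)\beta_v(p),\qquad F:\Delta_Y\to\R^d,\quad F(\nu)=\sum_y\nu_y\,y.\]
The hull of the support of $\phi(p)$ lies within $2\eta$ of $\conv X-p$. Hence $P\circ\phi=0$ on $\partial Q$. Moreover, for any $x_0\in X$, the map $F\circ\phi$ on $\partial Q$ is homotopic in $\R^d\setminus\{0\}$ to $p\mapsto x_0-p$. So $\phi$ represents a nonzero class in $H_d(\Delta_Y,W)$, where $W=\{F\neq0\}$.

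Suppose that $P\circ\phi<\gamma$ on $Q$. Since $P$ is positive on the compact set $F^{-1}(0)$, we can choose $0<a<b<\gamma$ with $\{P\leq2a\}\subset W$ and $\max P\circ\phi<b$. On the unit sphere of $\R^Y$, consider the smooth function $f(u)=P((u_y^2)_{y\in Y})$.

Let $u$ be a critical point with $0<f(u)<\gamma$. Near $u$, squaring maps the subsphere with the same support diffeomorphically into an open face of $\Delta_Y$. By Lemma~\ref{lem-index}, the Hessian of $f$ at $u$ has at least $d+1$ negative eigenvalues.

Let $\tilde f$ be a Morse function that is sufficiently $C^2$-close to $f$ and has $a$ and $b$ as regular values. By compactness, all its critical points with values in $[a,b]$ have index at least $d+1$. So $\{\tilde f\leq b\}$ arises from $\{\tilde f\leq a\}$ by attaching cells of dimension greater than $d$, see~\cite{milnor}, and the $d$-th homology of this pair vanishes. The map $\sqrt\phi$ sends $(Q,\partial Q)$ into the pair, and squaring sends the pair into $(\Delta_Y,W)$. Thus the class of $\phi$ is zero, a contradiction.

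Hence $P(\phi(p))\geq\gamma$ for some $p\in Q$. With probability at least $\gamma$, this $p$ lies within $2\eta$ of the hull of $D$ independent points of law $\mu_p$. Let $\eta\to0$ and pass to a convergent subsequence of these points $p$.
\end{proof}

We now choose the weights so as to obtain a fractional Birch partition.

\begin{proposition}\label{prop-fractional}
For every set $X$ of $n$ points in $\R^d$, there are a point $p$ and a symmetric probability distribution $\pi$ on $X^D$ with the following properties.
\begin{enumerate}[\rm i)]
\item Every coordinate is uniformly distributed on $X$.
\item $\pi(t)=0$ unless $p\in\conv t$.
\item $n^D\pi(t)\leq D^D\gamma^{-D-1}$ for all $t$, and $n^D\pi(t)\geq\gamma^D$ if $p$ is interior to $\conv t$.
\item $\sum_t\pi(t)\log(n^D\pi(t))\leq\log(1/\gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\eta>0$ put $h_p(t)=\exp(-\operatorname{dist}(p,\conv t)/\eta)$. Let $g_p$ minimize
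\[\log\sum_{t\in X^D}h_p(t)\,e^{g(t_0)+\dots+g(t_d)}+\frac\eta2\sum_xg(x)^2\]
subject to $\sum_xg(x)=0$. This function is strongly convex, so $g_p$ is unique and continuous in $p$. Apply Proposition~\ref{prop-selection} to the measures $\mu_p$ proportional to $e^{g_p}$. For the resulting point $p$, drop the subscript and put
\[Z=\sum_th(t)\prod_i\mu(t_i)\in[\gamma,1],\qquad\pi(t)=\frac{h(t)}Z\prod_i\mu(t_i).\]
Let $m$ be the law of one coordinate of $\pi$. Minimality gives $m(x)=1/n-\eta g(x)/D$.

We also have $m(x)=\mu(x)L(x)/Z$, where $L(x)\leq1$ is the mean of $h(x,t_1,\dots,t_d)$ for independent $t_i$ of law $\mu$. Lemma~\ref{lem-exchange}~i) and a union bound give $DL(x)\geq\gamma$. Hence
\[\gamma\mu(x)/D\leq m(x)\leq\mu(x)/\gamma.\]
Where $g$ is largest we have $m(x)\leq1/n$, and where it is smallest we have $m(x)\geq1/n$. It follows that $\gamma\leq n\mu(x)\leq D/\gamma$ for all $x$. In particular, $g$ stays bounded as $\eta\to0$.

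Pass to a subsequence along which $p$, $\mu$ and $\pi$ converge. The limit satisfies i)--iii), and $\pi(t)\leq\gamma^{-1}\prod_i\mu(t_i)$. So the sum in iv) is at most $\log(1/\gamma)+\frac Dn\sum_x\log(n\mu(x))$. The last term is nonpositive by Jensen's inequality.
\end{proof}

\section{On counting Birch partitions}\label{sec-birch}

From now on, we identify $x\in\R^d$ with the vector $(x,1)\in\R^D$. Any vector with positive last coordinate stands for the point on its ray. Convex hulls then become cones.

The next lemma describes what happens when the point $p$ is moved by rescaling parts of it.

\begin{lemma}\label{lem-rigid}
Let $Y=C_1\cup\dots\cup C_s$ be a partition. Let $p$ be generic for $Y$, and suppose that every edge of $H_p(Y)$ has exactly $d_i$ points in $C_i$, for all $i$. Let $p=p_1+\dots+p_s$ with $p_i\in\cone C_i$. Let $\lambda_1\geq\dots\geq\lambda_s\geq0$ with $\lambda_j>0$, and let $z=\sum_i\lambda_ip_i$ be generic for $Y$.

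If every edge of $H_z(Y)$ has exactly $d_i$ points in $C_i$ for all $i<j$, then every such edge has at least $d_j$ points in $C_j$. If moreover $j=s$, then $H_z(Y)=H_p(Y)$.
\end{lemma}

\begin{proof}
We use the following observation.
\begin{quote}
$(*)$ Let $y$ be generic for $Y$, let all edges of $H_y(Y)$ have exactly $a$ points in $A\subset Y$, and let $y-y'\in\cone(Y\setminus A)$. Then every subset of $Y$ whose cone contains $y'$ has at least $a$ points in $A$.
\end{quote}
Indeed, the union of such a subset with $Y\setminus A$ contains an edge of $H_y(Y)$.

Put $z_i=\sum_l\min(\lambda_l,\lambda_i)\,p_l$, so that $z_1=z$. We show by induction that for $i\leq j$ the point $z_i$ is generic and $H_{z_i}(Y)=H_z(Y)$. Suppose that this holds for some $i<j$. Put $A=C_1\cup\dots\cup C_i$ and $a=d_1+\dots+d_i$. A vector on the segment from $z_i$ to $z_{i+1}$ has the form
\[y'=\nu(p_1+\dots+p_i)+\sum_{l>i}\lambda_lp_l,\qquad0<\lambda_{i+1}\leq\nu\leq\lambda_i.\]
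Then $\nu p-y'\in\cone(Y\setminus A)$ and $z_i-y'\in\cone A$. By $(*)$, a set whose cone contains $y'$ has at least $a$ points in $A$ and at least $D-a$ points outside $A$. So the whole segment is generic. It therefore meets the boundary of no simplex spanned by $Y$, and $H_{z_{i+1}}(Y)=H_{z_i}(Y)$.

Finally, $\lambda_jp-z_j\in\cone(Y\setminus C_j)$, and $(*)$ gives the first assertion. For $j=s$ we have $z_s=\lambda_sp$.
\end{proof}

We also need the following result of Fox, Gromov, Lafforgue, Naor and Pach~\cite{fglnp}. Call $D$ sets \emph{homogeneous} for $z$ if either all or none of their transversals contain $z$ in the convex hull.

\begin{lemma}\label{lem-regularity}
For all $d$ and $\eta>0$ there is an $L_0$ with the following property. For every $L\geq L_0$, every finite $X\subset\R^d$ and every $z\in\R^d$, there is a partition of $X$ into $L$ parts, with sizes differing by at most one, such that all but an $\eta$-fraction of the $D$-tuples of parts are homogeneous for $z$.
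\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm-birch}]
For ii) we use the sets of $n=Dk$ points constructed in~\cite[Section~2]{bmn}. It is shown there that, for every $p$, one can discard at most $2d$ points and divide the others into $D$ types so that every simplex on the remaining points that contains $p$ has one vertex of each type. (For $d=1$ this is true of any set.) There are at most $n^{2d^2}$ choices for the blocks through the discarded points, and then at most $(k!)^d$ choices for the other blocks.

We turn to i). Suppose that there are $\alpha>0$ and a sequence of sets $X$, of sizes $n=Dk\to\infty$, with $B(X)<e^{-\alpha k}(k!)^d$. All asymptotic notation refers to this sequence, and we pass to subsequences freely. A small parameter $\eps>0$ is fixed in Step~3. Constants, including those in $O(\cdot)$, may depend on the sequence, but not on $k$ or $\eps$. Terms $o(\cdot)$ may depend on $\eps$.

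A sufficiently small perturbation does not increase $B(X)$. So we may assume that any $D$ points of $X$ are affinely independent, and that the affine hulls of $D$ pairwise disjoint $d$-subsets never have a common point. Then any point $z$ lies in the affine hull of at most $d^2n^{d-1}$ of the $d$-subsets. Hence, for fixed $M$, it is generic for all but $o(n^M)$ of the $M$-subsets.

Write $H_z=H_z(X)$. As $z$ varies, there are only $n^{O(1)}$ different families $H_z$, since they are determined by an arrangement of $\binom nd$ hyperplanes. Let $p$ and $\pi$ be given by Proposition~\ref{prop-fractional}. By ii) and iii) there, $|H_p|\geq2c_1n^D$ for a constant $c_1>0$.

\medskip\noindent\textbf{Step 1: Classes.}
For $A\subset X$, let $w(A)$ be the number of pairs $(\sigma,\sigma')$ of edges of $H_p$ with $\sigma'=\sigma-x+y$ for some $x\in A$ and $y\notin A$. Consider partitions $X=C_1\cup\dots\cup C_s$, defined along a subsequence, with $|C_i|\geq c_1n/2$ and $w(C_i)=o(n^{D+1})$ for all $i$. The trivial partition is one of them. Choose one with $s$ as large as possible, and call its parts \emph{classes}. There is a constant $c_2>0$ such that for large $k$
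\begin{equation}\label{eq-expansion}
w(A)\geq c_2|A|n^D\qquad\text{whenever }A\subset C_i\text{ and }|A|\leq|C_i|/2.
\end{equation}
To see this, let first $|A|\leq c_1n/2$. By Lemma~\ref{lem-exchange}~i), every $x\in A$ occurs in at least $c_1n^D$ pairs $(\sigma,\sigma-x+y)$ of edges, and at most $|A|n^d$ of them have $y\in A$. This gives \eqref{eq-expansion}. If larger sets $A$ had $w(A)=o(n^{D+1})$ along a subsequence, we could split $C_i$ into $A$ and $C_i\setminus A$, contrary to the choice of $s$.

The \emph{type} of a set $\sigma$ is the vector $(|\sigma\cap C_i|)_{i}$. Take two disjoint edges of different types, such that $p$ is generic for their union. By Lemma~\ref{lem-exchange}~ii), this union contains a pair counted by some $w(C_i)$. So only $o(n^{2D})$ pairs of edges have different types. Along a subsequence, all but $o(n^D)$ edges of $H_p$ therefore have one fixed type $\dd=(d_1,\dots,d_s)$. Since the coordinates of $\pi$ are uniform,
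\begin{equation}\label{eq-sizes}
|C_i|=d_ik+o(n).
\end{equation}
In particular, $d_i\geq1$ and $s\leq D$. The error term in \eqref{eq-sizes} is the obstacle that Steps~2 and~3 remove.

\medskip\noindent\textbf{Step 2: Directions in which to move $p$.}
An edge $\sigma\in H_p$ determines a decomposition $p=y_1(\sigma)+\dots+y_s(\sigma)$ with $y_i(\sigma)\in\cone(\sigma\cap C_i)$. For a uniformly random edge, $(y_i(\sigma))_i$ is a random point of $\R^{Ds}$. Apply Proposition~\ref{prop-selection} in $\R^{Ds}$, with its law as a constant family. We obtain a point $(p_1,\dots,p_s)$ that lies in the convex hull of $Ds+1$ independent copies with probability bounded below. Clearly $p=p_1+\dots+p_s$.

Put $M=D+D(Ds+1)$. A \emph{sample} is an $M$-tuple of distinct points of $X$. Its first $D$ points form its \emph{head}, and the others its \emph{tail} $R$. The sample is \emph{useful} if $p_i\in\cone(R\cap C_i)$ for all $i$. Since $|H_p|\geq2c_1n^D$, there is a constant $c_3>0$ such that, whatever the head, a random tail makes the sample useful with probability at least $c_3$.

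For all but $o(n^M)$ samples $S$, the point $p$ is generic for $S$ and all edges of $H_p(S)$ have type $\dd$. Some of these samples are useful, and hence no $p_i$ is zero. For $\lambda$ in the standard simplex $\Delta\subset\R^s$, we can thus define the point
\[z(\lambda)=\sum_i\lambda_ip_i.\]
It lies in the convex hull of every useful sample. Triangulate each such hull by starting with the simplex spanned by the head and placing the other points in order. For $z=z(\lambda)$, let $\tau_S(z)$ be the vertex set of the smallest face that contains $z$ in the triangulation of $S$.

An \emph{$i$-partner} of $x$ at $z$ is a $d$-set $\tau$ of type $\dd-e_i$ with $\tau\cup\{x\}\in H_z$. Put $\delta=c_1/(2D)$. We say that $x$ \emph{fits} class $i$ at $z$ if one of the following holds.
\begin{enumerate}[\rm a)]
\item $x$ has at least $\delta n^d$ $i$-partners at $z$.
\item $x\in C_i$, and at most $c_1n^D$ simplices of type $\dd$ contain $z$ in their interior.
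\end{enumerate}
Both are closed conditions on $z$. Every point fits some class. Indeed, if b) does not apply, then Lemma~\ref{lem-exchange}~i) turns each edge of type $\dd$ that avoids $x$ into a partner of $x$. Each partner arises at most $n$ times, so a) holds for some $i$.

\medskip\noindent\textbf{Step 3: Exact balance.}
Fix a small $\eps>0$. Choose $m=\lfloor\eps n\rfloor$ pairwise disjoint samples uniformly at random, and let $m'$ be the number of useful ones. For every family $H_z$ and every $j$, consider two counts:
\begin{itemize}
\item the chosen samples that contain an edge of $H_z$ with fewer than $d_j$ points in $C_j$;
\item the useful chosen samples whose head is an edge of $H_z$ with more than $d_j$ points in $C_j$.
\end{itemize}
Call the choice \emph{regular} if all these counts are within $n^{2/3}$ of their expectations. By the bounded differences inequality for random permutations and a union bound, this has probability $1-o(1)$.

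\medskip\noindent\textit{Claim A. For every regular choice there are a point $z$, a family $\mathcal M$ of $m'$ disjoint edges of $H_z$, and a partition $U_1\cup\dots\cup U_s$ of the remaining points such that:
\begin{enumerate}[\rm i)]
\item $|H_z\,\triangle\,H_p|=o(n^D)$, uniformly over the regular choices;
\item all but at most $d$ members of $\mathcal M$ are contained in distinct chosen samples;
\item $|U_i|=(k-m')d_i$, and every $x\in U_i$ has at least $\delta n^d$ $i$-partners at $z$.
\end{enumerate}}

\medskip
For $\lambda\in\Delta$ and $z=z(\lambda)$, the \emph{pool} consists of the points of $X$ that lie in no face $\tau_S(z)$, where $S$ runs over the useful chosen samples. It has at least $D(k-m')$ points. By general position, at most $d$ of the faces have fewer than $D$ vertices.

An \emph{assignment} consists of disjoint subsets $U_1,\dots,U_s$ of the pool, of total size $D(k-m')$, such that the points of $U_i$ fit class $i$. Let $\Phi(\lambda)$ be the convex hull of the vectors $(|U_i|-(k-m')d_i)_i$ over all assignments. It is nonempty, and its elements have coordinate sum zero.

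If $\lambda'$ is close enough to $\lambda$, then $\tau_S(z(\lambda))\subset\tau_S(z(\lambda'))$ for all $S$. As fitting is a closed condition, $\Phi(\lambda')\subset\Phi(\lambda)$. So Kakutani's theorem applies to the correspondence
\[(\lambda,v)\longmapsto\Big\{\frac{\lambda+v^+}{1+\sum_iv_i^+}\Big\}\times\Phi(\lambda)\]
on $\Delta\times[-n,n]^s$, where $v^+$ is the positive part of $v$. (This is the map familiar from the existence proof for market equilibria.) At a fixed point, $v\in\Phi(\lambda)$ and $v^+$ is a multiple of $\lambda$. Either $v^+\neq0$ or $v=0$, and in both cases
\begin{equation}\label{eq-fixed}
v_i\geq0\qquad\text{whenever }\lambda_i>0.
\end{equation}
Put $z=z(\lambda)$, and number the classes so that $\lambda_1\geq\dots\geq\lambda_t>0$ and $\lambda_i=0$ for $i>t$. We show by induction on $j\leq t$ that
\begin{equation}\label{eq-induction}
\text{all but }o(n^D)\text{ edges of }H_z\text{ have exactly }d_j\text{ points in }C_j.
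\end{equation}

Assume this for all smaller indices. Then all but $o(n^M)$ of the useful samples of $X$ satisfy the hypotheses of Lemma~\ref{lem-rigid}. The head of such a sample cannot be an edge of $H_z$ with fewer than $d_j$ points in $C_j$. As every head is useful with a fraction $c_3$ of the tails, there are only $o(n^D)$ edges of this kind.

This has two consequences. First, only $o(n)$ points outside $C_j$ fit class $j$, since each of them lies in $\delta n^d$ such edges. Second, by regularity, only $o(n)$ of the faces $\tau_S(z)$ have fewer than $d_j$ points in $C_j$.

Let $\theta$ be the fraction of all $D$-sets that are edges of $H_z$ with more than $d_j$ points in $C_j$. By regularity, at least $c_3\theta m-o(n)$ of the faces $\tau_S(z)$ are such edges. Hence every assignment satisfies
\[|U_j|\leq|C_j|-m'd_j-c_3\theta m+o(n).\]
With \eqref{eq-sizes} this gives $v_j\leq-c_3\theta m+o(n)$. Now \eqref{eq-fixed} forces $\theta=o(1)$, which proves \eqref{eq-induction}.

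By \eqref{eq-induction}, there is a useful sample $S$ for which $z$ is generic and all edges of $H_z(S)$ have exactly $d_1+\dots+d_t$ points in $C_1\cup\dots\cup C_t$. But $z\in\cone(S\cap(C_1\cup\dots\cup C_t))$, so one of these edges has all its $D$ points there. Thus $t=s$, and \eqref{eq-fixed} gives $v=0$.

The last assertion of Lemma~\ref{lem-rigid} shows that $H_z(S)=H_p(S)$ for all but $o(n^M)$ useful samples. Looking at their heads, we obtain i). In particular, condition b) does not apply at $z$.

Since $0\in\Phi(\lambda)$, there is a fractional assignment with exactly $(k-m')d_i$ points in class $i$. By the integrality of bipartite matching polytopes, there is a true one. We use the points of the pool that it leaves out to fill up the faces $\tau_S(z)$ to $D$-sets. These sets form $\mathcal M$, and Claim~A is proved.

\medskip\noindent\textbf{Step 4: Completing $\mathcal M$.}

\medskip\noindent\textit{Claim B. For small $\eps$ and large $k$, the set $U_1\cup\dots\cup U_s$ has at least $(k/e)^{d(k-m')}e^{-O(\eps k)}$ Birch partitions for $z$.}

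\medskip
All but $o(n^D)$ edges of $H_z$ have type $\dd$. By Claim~A~iii), only $o(n)$ points of $U_i$ lie outside $C_i$.

Apply Lemma~\ref{lem-regularity} to $X$ and $z$, with $\eta=\eps^4$ and a fixed $L\geq\eps^{-4}$. Put $b=\lfloor\eps^4n/L\rfloor$ and $\ell=n/b$, so that $\ell$ is bounded as $k\to\infty$. Cut the intersection of each part with each $U_i\cap C_i$ into \emph{cells} of $b$ points and a remainder of fewer than $b$ points. Only $O(\eps^4)\ell^D$ of the $D$-sets of cells are not homogeneous. Discard the $O(\eps^2)\ell$ cells that lie in more than $\eps^2\ell^d$ such sets. From now on, cell means a cell that was kept.

Call a $D$-set $I$ of cells \emph{full} if all its transversals are in $H_z$, and call these transversals \emph{tame}. For large $k$, every full set has type $\dd$. By Claim~A~i) and the choice of the cells,
\begin{equation}\label{eq-tame}
\begin{gathered}
\text{all but }O(\eps)n^D\text{ edges of }H_p\text{ are tame, and so are}\\
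\text{all but }O(\eps)bn^d\text{ of those that meet any given cell.}
\end{gathered}
\end{equation}
For full $I$, let $a_I$ be the mean of $n^D\pi(t)$ over its ordered transversals $t$. Their total probability is $\rho_I=D!\,a_I/\ell^D$. All but $o(n^D)$ of them contain $p$ in their interior. So Proposition~\ref{prop-fractional} and \eqref{eq-tame} show that $a_I$ lies between two positive constants, and that
\begin{equation}\label{eq-rho}
\sum_{I\ni V}\rho_I=(1+O(\eps))\frac D\ell\quad\text{for every cell }V,\qquad\sum_I\rho_I\log a_I\leq\log\frac1\gamma+O(\eps).
\end{equation}
For the last inequality we used the convexity of $x\log x$ on each $I$, and $x\log x\geq-1$ on the $O(\eps)n^D$ other tuples in the support of $\pi$.

\emph{Points outside the cells.} The number $u$ of points of $U_1\cup\dots\cup U_s$ that lie in no cell is $O(\eps^2)n$. Take them in a fixed order, and join each $x\in U_i$ to an $i$-partner. The partner must consist of unused points of cells that have so far lost fewer than $\eps b$ points. This forbids $O(\eps)n$ points, so there are always at least $\delta n^d/2$ choices.

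After this, a cell $V$ has $n_V=(1+O(\eps))b$ points left. The cells in $C_i$ together have exactly $k''d_i$ points left, where $k''=k-m'-u$.

\emph{Points in the cells.} We look for integers $x_I$, indexed by the full sets, with
\begin{equation}\label{eq-integer}
x_I=(1+O(\eps))k\rho_I,\qquad\sum_{I\ni V}x_I=n_V\quad\text{for all cells }V.
\end{equation}
Start with integers that satisfy the first condition and sum to $k''$. By \eqref{eq-rho}, the error at each cell is $O(\eps)b$. The errors sum to zero in each class.

Form a multigraph on the cells, with one link between $V$ and $V'$ for every pair of full sets $I$ and $I'=I-V+V'$. Links stay within classes. Lowering $x_I$ and raising $x_{I'}$ by one moves a unit of error along the link, and affects no other cell.

Let $\mathcal A$ be a set of at most half of the cells of a class, with union $A$. By \eqref{eq-tame}, only $O(\eps)|A|n^D$ of the pairs counted by $w(A)$ involve an edge that is not tame. Each link accounts for at most $b^{D+1}$ of the others. By \eqref{eq-expansion}, at least $c_2|\mathcal A|\ell^D/2$ links leave $\mathcal A$.

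Give every link the capacity $\lfloor K\eps k/\ell^{D+1}\rfloor$. If $K$ is a large constant, then the capacity of each such cut exceeds the total error in $\mathcal A$. By the max-flow min-cut theorem, an integer flow removes all errors. A full set takes part in at most $D\ell$ links, so $x_I$ changes by $O(\eps)k/\ell^D$. This proves \eqref{eq-integer}.

The remaining points can be partitioned in $\prod_Vn_V!/\prod_Ix_I!$ ways so that $x_I$ blocks are transversals of $I$, for every $I$. By Stirling's formula, \eqref{eq-rho} and \eqref{eq-integer}, the logarithm of this number is
\[Dk''\log\frac be-k''\log\frac{k\,D!}{e\,\ell^D}-\sum_Ix_I\log a_I+O(\eps k)\ \geq\ k''\log\frac{\gamma\,n^D}{e^d\,k\,D!}-O(\eps k).\]
Here $\gamma n^D/(k\,D!)=k^d$. Multiplying by the $(\delta n^d/2)^u$ choices made before gives Claim~B.

\medskip\noindent\textbf{Step 5: Counting the families $\mathcal M$.}
Fix the outcome of Claim~A for every regular choice of samples. Some pair $(H_z,m')$ occurs with probability at least $n^{-O(1)}$, and we keep only the choices that lead to it.

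The probability that $r$ prescribed disjoint $D$-sets lie in distinct chosen samples is at most
\[\frac{(mM^D)^r}{(n/2)^{Dr}}\leq\Big(\frac{(2M)^D}{n^d}\Big)^r.\]
By Claim~A~ii), at least $n^{-O(1)}(n^d/(2M)^D)^{m'}$ different families $\mathcal M$ therefore occur. Each of them has the number of completions given by Claim~B. A Birch partition contains at most $\binom k{m'}$ such families. As $m'\leq\eps Dk$, we conclude that
\[B_z(X)\geq(k/e)^{dk}\exp\big(-O(\eps\log(1/\eps))\,k\big).\]
For small $\eps$ and large $k$ this exceeds $e^{-\alpha k}(k!)^d$, a contradiction.
\end{proof}

\begin{remark*}
Hell~\cite{hell-birch} conjectured the upper bound $B_0(X)\leq(k!)^d$. It fails for every $d\geq2$ and large $k$. Give $Dk$ generic vectors in $\R^d$ independent random signs. By Wendel's argument~\cite{wendel}, each $D$-set then contains the origin in its convex hull with probability $2^{-d}$, and disjoint sets do so independently. So $B_0$ has mean
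\[\frac{(Dk)!}{(D!)^k\,k!}\,2^{-dk}=(k!)^d\,(2^{-d}/\gamma)^k\,e^{o(k)},\]
and $2^{-d}>\gamma$ for $d\geq2$. By Theorem~\ref{thm-birch}, the number $(k!)^d$ gives the order of the \emph{smallest} value of $B(X)$.
\end{remark*}

\section{On counting Tverberg partitions}\label{sec-tverberg}

\begin{proof}[Proof of Theorem~\ref{thm-tverberg}]
A uniformly random subset of size $(q-1)D+1$ can be chosen inside a uniformly random subset of size $qD$. So it suffices to treat the case $|X|=qD$. By Theorem~\ref{thm-birch}, the set $X$ has at least $e^{-\alpha q/2}(q!)^d$ Birch partitions.

Let $\sigma_1,\dots,\sigma_q$ be one of them. The system
\[\sum_{x\in\sigma_1}\mu_x=1,\qquad\sum_{x\in\sigma_j}\mu_x\,(x,1)=\sum_{x\in\sigma_1}\mu_x\,(x,1)\quad(2\leq j\leq q)\]
has a nonnegative solution. It consists of $(q-1)D+1$ equations, so there is such a solution with at most $(q-1)D+1$ nonzero entries. Hence we can delete $d$ points from the blocks and keep a common point of their hulls. This gives a Tverberg partition of a subset $Y$ of the required size.

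A given Tverberg partition of a given $Y$ arises from at most $q^d$ Birch partitions, and there are at most $(qD)^d$ subsets $Y$. So the mean of $T(Y)$ is at least $e^{-\alpha q/2}(q!)^d(q^2D)^{-d}$, which is enough for large $q$.
\end{proof}

\section{Further questions}

The proof of Theorem~\ref{thm-tverberg} gives no control over which $d$ points are deleted. For a set of exactly Tverberg's size, the point $z$ in Step~3 would have to lie on lower-dimensional faces of total codimension $d$.

\begin{problem}
Does every set $Y$ of $(q-1)(d+1)+1$ points in $\R^d$ satisfy $T(Y)\geq e^{-o(q)}((q-1)!)^d$?
\end{problem}

In Theorem~\ref{thm-birch}, the upper bound differs from $(k!)^d$ only by a polynomial factor.

\begin{problem}
Is $B(X)\geq k^{-O(1)}(k!)^d$ for every set $X$ of $k(d+1)$ points in $\R^d$?
\end{problem}

\begin{thebibliography}{99}
\bibitem{barany} I.~B\'ar\'any, A generalization of Carath\'eodory's theorem, \emph{Discrete Math.} 40 (1982), 141--152.
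\bibitem{survey} I.~B\'ar\'any and P.~Sober\'on, Tverberg's theorem is 50 years old: a survey, \emph{Bull. Amer. Math. Soc.} 55 (2018), 459--492.
\bibitem{birch} B.~J.~Birch, On $3N$ points in a plane, \emph{Proc. Cambridge Philos. Soc.} 55 (1959), 289--293.
\bibitem{bb} M.~Blagojevi\'c and P.~V.~M.~Blagojevi\'c, The number of Tverberg partitions beyond prime powers, arXiv:2610.32086.
\bibitem{bf} E.~Boros and Z.~F\"uredi, The number of triangles covering the center of an $n$-set, \emph{Geom. Dedicata} 17 (1984), 69--77.
\bibitem{bmn} B.~Bukh, J.~Matou\v{s}ek and G.~Nivasch, Stabbing simplices by points and flats, \emph{Discrete Comput. Geom.} 43 (2010), 321--338.
\bibitem{ck} B.~Cuckler and J.~Kahn, Entropy bounds for perfect matchings and Hamiltonian cycles, \emph{Combinatorica} 29 (2009), 327--335.
\bibitem{fglnp} J.~Fox, M.~Gromov, V.~Lafforgue, A.~Naor and J.~Pach, Overlap properties of geometric expanders, \emph{J. Reine Angew. Math.} 671 (2012), 49--83.
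\bibitem{gromov} M.~Gromov, Singularities, expanders and topology of maps. Part 2, \emph{Geom. Funct. Anal.} 20 (2010), 416--526.
\bibitem{hell-number} S.~Hell, On the number of Tverberg partitions in the prime power case, \emph{European J. Combin.} 28 (2007), 347--355.
\bibitem{hell-birch} S.~Hell, On the number of Birch partitions, \emph{Discrete Comput. Geom.} 40 (2008), 586--594.
\bibitem{hell-constraints} S.~Hell, Tverberg's theorem with constraints, \emph{J. Combin. Theory Ser. A} 115 (2008), 1402--1416.
\bibitem{karasev} R.~Karasev, A simpler proof of the Boros--F\"uredi--B\'ar\'any--Pach--Gromov theorem, \emph{Discrete Comput. Geom.} 47 (2012), 492--495.
\bibitem{km} P.~Keevash and R.~Mycroft, A geometric theory for hypergraph matching, \emph{Mem. Amer. Math. Soc.} 233 (2015), no.~1098.
\bibitem{mn} F.~C.~Marques and A.~Neves, Min-max theory and the Willmore conjecture, \emph{Ann. of Math.} 179 (2014), 683--782.
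\bibitem{milnor} J.~Milnor, \emph{Morse Theory}, Princeton University Press, 1963.
\bibitem{soberon} P.~Sober\'on, An elementary proof of Sierksma's conjecture for seven points in the plane, arXiv:2604.18485.
\bibitem{tverberg} H.~Tverberg, A generalization of Radon's theorem, \emph{J. London Math. Soc.} 41 (1966), 123--128.
\bibitem{vz} A.~Vu\v{c}i\'c and R.~T.~\v{Z}ivaljevi\'c, Note on a conjecture of Sierksma, \emph{Discrete Comput. Geom.} 9 (1993), 339--349.
\bibitem{wendel} J.~G.~Wendel, A problem in geometric probability, \emph{Math. Scand.} 11 (1962), 109--111.
\end{thebibliography}

\end{document}
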